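\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem*{The*}{Theorem}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}[Pro]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Pro]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}

\begin{document}

\title[Special Legendrian embeddings of Fermat curves]{Special Legendrian embeddings of Fermat curves in $\Sp^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $k\geq3$ the Fermat curve of degree $k$ admits a conformal special Legendrian embedding into $\Sp^5$. For large $k$ this is a theorem of Heller, Ouyang and Pedit, obtained by loop group methods. Our embedding minimizes the Dirichlet energy among all maps that are equivariant under a finite group. The Legendrian condition follows from an integral inequality, and embeddedness from the maximum principle.
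\end{abstract}
\maketitle

\section{Introduction}

Special Lagrangian submanifolds of Calabi--Yau manifolds were introduced by Harvey and Lawson \cite{HL} as a class of volume minimizers, and they underlie the Strominger--Yau--Zaslow picture of mirror symmetry \cite{SYZ}. In complex dimension three, their simplest singularities are modelled on special Lagrangian cones in $\C^3$. The link of such a cone is a special Legendrian surface in $\Sp^5$, and the cone is smooth away from its vertex when the link is embedded. One would therefore like to know which compact surfaces occur as embedded links.

A link of genus zero is a great sphere \cite{Yau}, while tori exist in abundance and can be studied as an integrable system \cite{CU,Ha,CMcI}. In higher genus, Haskins and Kapouleas \cite{HaK} obtained immersed examples of every odd genus and of genus four by gluing. Wang \cite{Wang} proposed to minimize area among Lagrangian discs with free boundary and to reflect the solution. This gives Hamiltonian stationary surfaces of genus $\frac12(k-1)(k-2)$ in $\CP^2$, which may have branch points and conical singularities.

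The first examples of genus greater than one known to be embedded are due to Heller, Ouyang and Pedit \cite{HOP}, who embedded the Fermat curves of all sufficiently large degrees $k$. They solve a monodromy problem for loops of Fuchsian systems by an implicit function theorem at $k=\infty$, and they deduce embeddedness by matching two asymptotic regimes. The purpose of this paper is to give a short proof of their theorem which does not require $k$ to be large.

\begin{The*}
For every integer $k\geq3$, the Fermat curve of degree $k$, which has genus $\frac12(k-1)(k-2)$, admits a smooth conformal special Legendrian embedding into $\Sp^5$.
\end{The*}

The range $k\geq3$ is the one expected in \cite{HOP}. From that paper we take the choice of the Fermat curve and of the symmetries, but we use none of its results. We do not discuss whether our surfaces coincide with theirs for large $k$, nor do we recover their area asymptotics or their second, immersed, family.

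\medskip
\noindent
{\bf Overview.}
The Fermat curve $\Sigma$ is tiled by $2k^2$ copies of a triangle $T$, which are permuted by a group $G$. In Section~\ref{sec:setup} we let $G$ act on each coordinate of $\C^3$ through a dihedral group, whose fundamental domain is a sector $W\subset\C$ of angle $\pi/k$. In Section~\ref{sec:harmonic} we minimize the energy among \emph{all} equivariant maps $f\colon\Sigma\to\Sp^5$. Since neither a homotopy class nor the Legendrian condition is prescribed, a minimizer exists by the direct method. Folding $\C$ onto $W$, we arrange that $f(T)\subset W^3$. This inclusion plays the role that positivity plays for a first eigenfunction, and the rest of the proof is derived from it.

In Section~\ref{sec:leg} we integrate two conservation laws for $f$ to a map $F\colon\Sigma\to\C^3\oplus\R$. Used as a test function, $F$ shows that $f$ is Legendrian and weakly conformal. In Section~\ref{sec:em} we prove that $f$ is an embedding by counting zeros of linear functions of $f$ on $\partial T$.

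Several ingredients have a history. Building an embedded surface from a piece confined to a fundamental domain goes back to Lawson \cite{La}, and reflections in Lagrangian planes appear in \cite{Wang,HOP}. Equivariant harmonic maps are used to produce minimal surfaces in spheres by Song \cite{Song} and Ros \cite{Ros}. First eigenfunctions and their nodal domains on surfaces with reflection symmetries are central to the work of Karpukhin, Kusner, McGrath and Stern \cite{KKMS}. The map $F$ is an instance of the surface in $\R^7$ that the octonionic cross product associates with a harmonic map to $\Sp^6$; see Morais and Pacheco \cite{MP}. Its use as a test function that forces the Legendrian condition appears to be new.

\section{Special Legendrian surfaces and the Fermat curve}\label{sec:setup}

\subsection{Special Legendrian surfaces and harmonic maps}
On $\C^n$ we write $\langle v,w\rangle=\sum_j\bar v_jw_j$ and $v\cdot w=\Re\langle v,w\rangle$. Let $\Sigma$ be a compact connected Riemann surface with a conformal metric, and let $\Delta=\operatorname{div}\nabla$. A map $f\colon\Sigma\to\Sp^5\subset\C^3$ is \emph{Legendrian} if the form
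\[
\alpha=\Im\langle f,df\rangle
\]
vanishes, and \emph{harmonic} if $\Delta f+|df|^2f=0$. A conformal harmonic immersion is minimal. An immersion is \emph{special Legendrian} if its cone is calibrated by $\Re(dz_1\wedge dz_2\wedge dz_3)$. Besides basic Sobolev theory and linear elliptic regularity, we use four classical facts.

\begin{enumerate}[(F1)]
\item A minimal Legendrian immersion of $\Sigma$ has constant phase, and so becomes special Legendrian after multiplication by a suitable unit complex number \cite[Section III.2]{HL}; see also \cite{Ha}.
\item A weak solution $f\in H^1(\Sigma,\Sp^5)$ of $\Delta f+|df|^2f=0$ is smooth \cite{Hel}.
\item Let $u\not\equiv0$ be a real solution of $\Delta u+qu=0$ on $\Sigma$, where $q$ is smooth. In a holomorphic coordinate $w$ centred at a zero, $u=\Re(aw^n)+O(|w|^{n+1})$ for some $a\neq0$ and $n\geq1$. The zero set of $u$ is a finite graph, with $2n$ arcs issuing from a zero of order $n$ \cite{HW,Cheng}. In particular, $u$ does not vanish on an open set.
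\item A smooth nonnegative superharmonic function $u\not\equiv0$ on a connected domain is positive in the interior. If it vanishes at a smooth boundary point, its normal derivative there is nonzero \cite[Lemma 3.4 and Theorem 3.5]{GT}.
\end{enumerate}

\subsection{The fundamental triangle}
From now on $k\geq3$, $\beta=\pi/k$, and
\[
\Sigma=\{[X_1:X_2:X_3]\in\CP^2\mid X_1^k+X_2^k+X_3^k=0\}
\]
carries the metric induced from $\CP^2$. Let $A\cong\Z_k\times\Z_k$ be the group of maps $X_j\mapsto a_jX_j$ with $a_j^k=1$, and let $A_j\cong\Z_k$ be the subgroup that rescales $X_j$ only. The projection $[X_2:X_3]$ identifies $\Sigma/A_1$ with $\CP^1$, and likewise $\Sigma/A_2$ and $\Sigma/A_3$ are spheres. Together with complex conjugation $c$, the group $A$ generates a group $G$ of $2k^2$ isometries.

Setting $x_j=X_j^k$ identifies $\Sigma/A$ with the projective line $x_1+x_2+x_3=0$. The three branch values $x_j=0$ divide the real circle of this line into three arcs. On the $m$-th arc, the sign of $x_m$ is opposite to that of the other two coordinates. The numbers
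\[
y_1=-x_2\bar x_3,\qquad y_2=-x_3\bar x_1,\qquad y_3=-x_1\bar x_2
\]
are defined up to a common positive factor and have the same imaginary part. The real circle bounds the hemisphere $\{\Im y_j>0\}$, and on the $m$-th arc we have $y_m<0$ and $y_j>0$ for $j\neq m$.

Let $\mathring T\subset\Sigma$ be one component of the preimage of this hemisphere. Its closure $T$ is a triangle with angles $\beta$ which meets every $G$-orbit exactly once. Let $P_j$ be the vertex with $X_j=0$; it is fixed by $A_j$. Let $S_m$ be the open side opposite to $P_m$. It lies over the $m$-th arc, and is therefore fixed pointwise by an antiholomorphic involution $s_m\in G$.

\subsection{Symmetries}
At most one $X_j$ vanishes at any point of $\Sigma$. Hence, for constants with $\epsilon_j^k=-1$, dividing the vector
\[
(\epsilon_1X_2\bar X_3,\ \epsilon_2X_3\bar X_1,\ \epsilon_3X_1\bar X_2)
\]
by its length defines a smooth map $\phi\colon\Sigma\to\Sp^5$. It is \emph{equivariant}, meaning $\phi\circ\gamma=\rho(\gamma)\phi$ for all $\gamma\in G$, with respect to the real orthogonal representation
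\[
\rho(a)=\diag(a_2\bar a_3,\,a_3\bar a_1,\,a_1\bar a_2)\quad(a\in A),\qquad
\rho(c)z=(\epsilon_1^2\bar z_1,\,\epsilon_2^2\bar z_2,\,\epsilon_3^2\bar z_3).
\]
Write $\rho=\rho_1\oplus\rho_2\oplus\rho_3$. The kernel of $\rho_j$ is $A_j$, and its image is the dihedral group of the maps $z\mapsto\omega z$ and $z\mapsto\omega\bar z$ with $\omega^k=1$. Every orbit of this group contains exactly one point of the sector
\[
W=\{re^{i\theta}\mid r\geq0,\ 0\leq\theta\leq\beta\}.
\]

Since $\phi_j^k$ is a positive multiple of $y_j$, we can and do choose $\epsilon_j$ so that $\phi_j(T)\subset W$. Then $\phi_j$ has argument $\beta$ on $S_j$ and argument $0$ on the other two sides. As the reflection $\rho_j(s_m)$ fixes $\phi_j(S_m)$, we obtain
\begin{equation}\label{eq:refl}
\rho(s_m)z=D_m^2\bar z,
\end{equation}
where $D_m$ is the diagonal matrix with $m$-th entry $e^{i\beta}$ and other diagonal entries $1$.

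\section{Construction of an equivariant harmonic map}\label{sec:harmonic}

\subsection{Function spaces and folding}
Let $V_0$ be the space of $G$-invariant functions in $H^1(\Sigma,\R)$. For $j=1,2,3$, let $V_j$ be the real vector space of $\rho_j$-equivariant functions in $H^1(\Sigma,\C)$. A function that is $H^1$ on each tile $\gamma T$ is $H^1$ on $\Sigma$ exactly when its traces match along the sides. Thus restriction to $T$ identifies $V_0$ with $H^1(T,\R)$ and, by \eqref{eq:refl}, identifies $V_j$ with the space of $u\in H^1(T,\C)$ such that
\begin{equation}\label{eq:bc}
u\in e^{i\beta}\R\ \text{ on }S_j,\qquad u\in\R\ \text{ on the other two sides.}
\end{equation}

\begin{Lem}\label{lem:fold}
For $j=1,2,3$ and $u\in V_j$ there is $u^\sharp\in V_j$ with $|u^\sharp|=|u|$, $|du^\sharp|\leq|du|$ and $u^\sharp(T)\subset W$.
\end{Lem}
\begin{proof}
The function $\tau(\theta)=\min\{\dist(\theta,\pi\Z),\beta\}$ is $1$-Lipschitz on $\R/2\pi\Z$. By the law of cosines, the map $\Pi\colon\C\to W$, $re^{i\theta}\mapsto re^{i\tau(\theta)}$, is $1$-Lipschitz as well. It preserves the modulus and maps each of the lines $\R$ and $e^{i\beta}\R$ into itself. Hence $\Pi\circ u|_T$ satisfies \eqref{eq:bc}, and we let $u^\sharp$ be its equivariant extension.
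\end{proof}

\begin{Rem}\label{rem:average}
If $u$ is equivariant and $q$ is invariant, then $\int_\Sigma(du\cdot d\xi-q\,u\cdot\xi)$ does not change when the smooth test function $\xi$ is replaced by its equivariant average over $G$. To verify $\Delta u+qu=0$ weakly on all of $\Sigma$, it therefore suffices to use equivariant test functions. The same holds for invariant $u$.
\end{Rem}

\subsection{The minimizer}

\begin{Pro}\label{pro:exist}
There is a smooth equivariant harmonic map $f\colon\Sigma\to\Sp^5$ with $f(T)\subset W^3$.
\end{Pro}
\begin{proof}
The set of $f\in V_1\times V_2\times V_3$ with $|f|=1$ almost everywhere contains $\phi$, and it is closed under weak $H^1$-limits by Rellich's theorem. So it contains a minimizer $f$ of $\int_\Sigma|df|^2$. By Lemma~\ref{lem:fold} we may assume $f(T)\subset W^3$. For smooth equivariant $\xi$, differentiating the energy of $(f+t\xi)/|f+t\xi|$ at $t=0$ gives $\int_\Sigma(df\cdot d\xi-|df|^2f\cdot\xi)=0$. By Remark~\ref{rem:average}, $f$ is weakly harmonic, and by (F2) it is smooth.
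\end{proof}

We fix such a map $f=(f_1,f_2,f_3)$ and put $q=|df|^2$. Every real linear function $u$ of $f$ solves
\begin{equation}\label{eq:lin}
\Delta u+qu=0.
\end{equation}
For $j\neq m$, the value $f_j(P_m)$ lies on both lines in \eqref{eq:bc} and hence is zero. Therefore
\begin{equation}\label{eq:vert}
f(P_1)=(1,0,0),\qquad f(P_2)=(0,1,0),\qquad f(P_3)=(0,0,1).
\end{equation}
In particular $q\not\equiv0$. We write $r_j=|f_j|$.

\begin{Lem}\label{lem:sector}
On $\mathring T$ we have $f_j=r_je^{i\theta_j}$ with $r_j>0$ and $0<\theta_j<\beta$.
\end{Lem}
\begin{proof}
The functions $\Im f_j$ and $-\Im(e^{-i\beta}f_j)$ are nonnegative on $T$, hence superharmonic there by \eqref{eq:lin}. If one of them vanished identically on $T$, then $f_j(\Sigma)$ would lie in a real line by (F3). But $f_j(\Sigma)$ contains all $k$-th roots of unity by \eqref{eq:vert} and equivariance, and $k\geq3$. So both functions are positive on $\mathring T$ by (F4).
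\end{proof}

\subsection{Two eigenvalue estimates}
For scalar or vector valued $u$, set
\[
I(u)=\int_\Sigma\bigl(|du|^2-q|u|^2\bigr).
\]
Since $q\geq0$ and $q\not\equiv0$, the expression $\int_\Sigma(|du|^2+q|u|^2)$ is equivalent to the squared $H^1$-norm. The minima in the next two proofs are thus attained, by Rellich's theorem.

\begin{Lem}\label{lem:ground}
For $j=1,2,3$ we have $I\geq0$ on $V_j$.
\end{Lem}
\begin{proof}
Let $u\in V_j$ minimize $\int|du|^2$ subject to $\int q|u|^2=1$, and let $\lambda$ be the minimum. By Lemma~\ref{lem:fold} we may assume $u(T)\subset W$. Testing the equation of $u$ with $f_j$, and that of $f_j$ with $u$, gives
\[
\lambda\int_\Sigma q\,u\cdot f_j=\int_\Sigma du\cdot df_j=\int_\Sigma q\,u\cdot f_j.
\]
The function $u\cdot f_j$ is invariant, and on $T$ it is at least $|u|\,r_j\cos\beta$. As $\beta<\pi/2$ and $r_j>0$ on $\mathring T$, the last integral is positive. Hence $\lambda=1$.
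\end{proof}

\begin{Lem}\label{lem:gap}
If $\psi\in V_0$ is nonzero and $\int_\Sigma q\psi=0$, then $I(\psi)>0$.
\end{Lem}
\begin{proof}
Let $u\in V_0$ minimize $\int|du|^2$ subject to $\int qu=0$ and $\int qu^2=1$, and let $\mu>0$ be the minimum. Since $\psi$ is nonconstant and $I(\psi)\geq(1-\mu^{-1})\int|d\psi|^2$, it suffices to show $\mu>1$. The multiplier of the first constraint vanishes, as one sees by testing with a constant. So $u$ is a smooth solution of $\Delta u+\mu qu=0$, and it changes sign on $T$. Choose components $\Omega_\pm$ of $T\cap\{\pm u>0\}$.

One of $\Omega_\pm$ misses a side of $T$. Otherwise, choose a point of $\Omega_+$ on each of the three sides. These points cut $\partial T$ into three arcs, each of which misses one side, so $\Omega_-$ meets at least two of the arcs. Then two points of $\Omega_+$ separate two points of $\Omega_-$ on $\partial T$. Paths joining these pairs in $\Omega_+$ and in $\Omega_-$ would have to intersect, which is impossible.

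Say that $\Omega_+$ misses $S_j$. Let $v$ be the Lipschitz function on $T$ which equals $u$ on $\Omega_+$ and $0$ elsewhere. Testing the equation of $u$ with the invariant extension of $v$ gives $\int_T|dv|^2=\mu\int_Tqv^2$. On the other hand, $v$ is real and vanishes on $S_j$, so it satisfies \eqref{eq:bc} and also extends to some $\tilde v\in V_j$. If $\mu\leq1$, then $I(\tilde v)\leq0$. By Lemma~\ref{lem:ground}, $\tilde v$ then minimizes $I$ on $V_j$ and so solves \eqref{eq:lin}. This contradicts (F3), because $\Re\tilde v$ vanishes on $\Omega_-$ but not on $\Omega_+$.
\end{proof}

\section{The Legendrian condition}\label{sec:leg}

Let $\times$ be the complex bilinear cross product on $\C^3$. For $v,w\in\C^3$ and a diagonal unitary matrix $M$,
\begin{equation}\label{eq:cross}
|v\times w|^2=|v|^2|w|^2-|\langle v,w\rangle|^2,\qquad
\overline{Mv\times Mw}=\overline{\det M}\;M\,\overline{v\times w}.
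\end{equation}
With $*$ the Hodge star of $\Sigma$, define the $\C^3$-valued $1$-form
\[
\eta=ie^{i\beta}\,\overline{f\times{*df}}.
\]

\begin{Lem}\label{lem:primitive}
There are smooth functions $g\in V_1\times V_2\times V_3$ and $\psi\in V_0$ with $dg=\eta$, $d\psi=*\alpha$ and $\int_\Sigma q\psi=0$.
\end{Lem}
\begin{proof}
Both forms are closed, because $\Delta f=-qf$ gives
\[
{*d}(f\times{*df})=f\times\Delta f=0,\qquad {*d}{*\alpha}=\Im\bigl(|df|^2+\langle f,\Delta f\rangle\bigr)=0.
\]
An element $a\in A$ commutes with $*$, and $\rho(a)$ is unitary with determinant $1$. Hence $a$ preserves $*\alpha$, and $a^*\eta=\rho(a)\eta$ by \eqref{eq:cross}. The reflection $s_1$ changes the signs of both $*$ and $\alpha$, so it preserves $*\alpha$. Moreover, \eqref{eq:refl} and \eqref{eq:cross} with $M=D_1^2$ give
\[
s_1^*\eta=-ie^{i\beta}e^{-2i\beta}D_1^2\,(f\times{*df})=D_1^2\bar\eta.
\]
Since $A$ and $s_1$ generate $G$, the form $\eta$ is equivariant and $*\alpha$ is invariant.

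In particular, the component $\eta_j$ and the form $*\alpha$ are invariant under $A_j=\ker\rho_j$. They are therefore exact, since
\[
H^1_{\mathrm{dR}}(\Sigma;\C)^{A_j}\cong H^1(\Sigma/A_j;\C)=H^1(\CP^1;\C)=0.
\]
Choose primitives with $\int qg=0$ and $\int q\psi=0$. For $\gamma\in G$, the functions $g\circ\gamma-\rho(\gamma)g$ and $\psi\circ\gamma-\psi$ are constant and have integral zero against $q$. So they vanish.
\end{proof}

\begin{The}\label{the:leg}
The map $f$ is Legendrian and weakly conformal.
\end{The}
\begin{proof}
Consider $F=(g,\psi)\colon\Sigma\to\C^3\oplus\R$. As $|f|=1$, we have $\langle f,df\rangle=i\alpha$, and \eqref{eq:cross} gives $|\eta|^2=q-|\alpha|^2$. Hence
\[
|dF|^2=q.
\]
Let $f_x,f_y$ be the derivatives of $f$ along an oriented orthonormal basis at a point. Since $*^2=-1$ on $1$-forms,
\[
\Delta F={*d}{*dF}=-2\bigl(ie^{i\beta}\,\overline{f_x\times f_y},\ \Im\langle f_x,f_y\rangle\bigr).
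\]
Using \eqref{eq:cross} again, we find
\[
|\Delta F|^2=4|f_x|^2|f_y|^2-4(f_x\cdot f_y)^2=q^2-\bigl(|f_x|^2-|f_y|^2\bigr)^2-4(f_x\cdot f_y)^2.
\]
Thus $|\Delta F|\leq q$, with equality exactly where $df$ is conformal or zero. Integration by parts now yields
\begin{equation}\label{eq:chain}
\int_\Sigma q=\int_\Sigma|dF|^2\leq\int_\Sigma|F|\,|\Delta F|\leq\int_\Sigma q|F|\leq\frac12\int_\Sigma q\,(1+|F|^2)=\int_\Sigma q-\frac12I(F).
\end{equation}
So $I(F)=I(g_1)+I(g_2)+I(g_3)+I(\psi)\leq0$. By Lemmas~\ref{lem:ground} and~\ref{lem:gap}, this forces $\psi=0$ and $I(F)=0$. The first conclusion gives $\alpha=0$. By the second, equality holds throughout \eqref{eq:chain}. Wherever $q>0$, we obtain first $|F|=1$ and then $|\Delta F|=q$. Hence $f$ is weakly conformal.
\end{proof}

\section{Embeddedness}\label{sec:em}

\subsection*{Strategy}
Because $f(T)\subset W^3$, the problem reduces to the triangle $T$. On its sides we use the ratio $r_1/r_2$ as a coordinate. In its interior we use the arguments $(\theta_1,\theta_2)$, a choice suggested by the description of Lagrangian pairs of pants as graphs over triangles in a torus \cite{Mat,Li}. The proof that these are coordinates adapts the nodal line argument of Rad\'o and Kneser for planar harmonic maps; see \cite[Chapter 3]{Du}.

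\subsection{The boundary of the triangle}

\begin{Lem}\label{lem:side}
Along each side $S_m$, the functions $r_1,r_2,r_3$ are positive and $r_1/r_2$ has nowhere vanishing derivative. In particular, $df$ has rank two along $S_m$.
\end{Lem}
\begin{proof}
By \eqref{eq:refl}, the map $h=D_m^{-1}f$ satisfies $h\circ s_m=\bar h$. Along $S_m$ we therefore have $h=r:=(r_1,r_2,r_3)$ and $\partial_\nu h=in$ with $n\in\R^3$, where $\nu$ is the unit normal. By Lemma~\ref{lem:sector}, the solutions $\Re h_j$ and $\Im h_j$ of \eqref{eq:lin} have no zeros in $\mathring T$, so (F4) applies to each of them or to its negative. As $\Im h_j=0$ on $S_m$, we get $n_j\neq0$. As $\partial_\nu\Re h_j=0$ on $S_m$, we get $r_j>0$.

Let a prime denote the arclength derivative along $S_m$. The equations $|f|=1$, $\alpha=0$, $d\alpha=0$ and weak conformality give, in this order,
\[
r\cdot r'=0,\qquad r\cdot n=0,\qquad r'\cdot n=0,\qquad |r'|=|n|.
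\]
Since $|r|=1$, it follows that $r\times r'=\pm n$. Hence $r_1r_2'-r_2r_1'=\pm n_3\neq0$.
\end{proof}

\begin{Lem}\label{lem:vertex}
The differential $df$ has rank two at each vertex $P_m$.
\end{Lem}
\begin{proof}
Let $j\neq m$. A suitable constant multiple $w$ of $X_m/X_j$ is a holomorphic coordinate centred at $P_m$ in which $T$ is locally the sector $W$. By \eqref{eq:vert} and (F3),
\[
f_j=aw^n+b\bar w^n+O(|w|^{n+1}),\qquad n\geq1,\quad(a,b)\neq(0,0).
\]
A generator of $A_m$ multiplies $w$ by $\omega=e^{2i\beta}$ and $f_j$ by $\omega^{\pm1}$. If $ab\neq0$, then $\omega^n=\omega^{\pm1}=\bar\omega^n$, which is impossible as $\omega$ is not real. So the leading term is $aw^n$ or $b\bar w^n$, and its argument varies by $n\beta$ across $W$. It maps $W$ into $W$, since $f_j(T)\subset W$ and $W$ is a closed cone. Hence $n=1$.
\end{proof}

\subsection{The interior of the triangle}

\begin{Pro}\label{pro:interior}
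The map $(\theta_1,\theta_2)\colon\mathring T\to\R^2$ is an injective immersion.
\end{Pro}
\begin{proof}
Fix $p\in\mathring T$, and consider the solutions
\[
u_j=\Im\bigl(e^{-i\theta_j(p)}f_j\bigr)\quad(j=1,2),\qquad u=au_1+bu_2
\]
of \eqref{eq:lin}, where $(a,b)\in\R^2\setminus\{0\}$. They vanish at $p$, and $du_j=r_j\,d\theta_j$ at $p$.

We claim that $u$ has at most three zeros on $\partial T$. On each side, $u_j$ is a constant multiple of $r_j$. Since $0<\theta_j(p)<\beta$, the constant is positive on $S_j$ and negative on the other two sides. If $ab=0$, the zeros of $u$ on $\partial T$ are thus two of the vertices. If $ab\neq0$, then $P_3$ is the only vertex at which $u$ vanishes, and each side contains at most one zero by Lemma~\ref{lem:side}. Moreover, there is no zero on $S_3$ if $ab>0$, and none on $S_1$ if $ab<0$. This proves the claim.

By the claim and (F3), $N=T\cap\{u=0\}$ is a finite graph. It contains no cycle. Indeed, $v=\Re(f_1+f_2+f_3)$ solves \eqref{eq:lin} and is positive on $T$, so that $\operatorname{div}(v^2\nabla(u/v))=0$ there. By the maximum principle, $u$ would vanish on the region enclosed by a cycle, contrary to (F3). So the components of $N$ are trees. By (F3) their leaves lie on $\partial T$, and hence there are at most three leaves in total.

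If $du(p)=0$, then at least four arcs of $N$ issue from $p$, and the tree through $p$ has at least four leaves. Therefore $du(p)\neq0$ for all $(a,b)\neq0$. As $p$ was arbitrary, $d\theta_1\wedge d\theta_2$ vanishes nowhere on $\mathring T$.

Finally, take $u=u_1$, whose zeros on $\partial T$ are $P_2$ and $P_3$. A component of $N$ that meets $\mathring T$ has at least two leaves, which must be these two points. So there is only one such component, and it is an arc from $P_2$ to $P_3$. The level set $\{\theta_1=\theta_1(p)\}=N\cap\mathring T$ is thus a connected regular curve. Since $d\theta_1\wedge d\theta_2\neq0$, the function $\theta_2$ is strictly monotone along it, and takes the value $\theta_2(p)$ only at $p$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{The}\label{the:embedded}
The map $f\colon\Sigma\to\Sp^5$ is a conformal minimal Legendrian embedding.
\end{The}
\begin{proof}
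By Lemmas~\ref{lem:side} and~\ref{lem:vertex} and Proposition~\ref{pro:interior}, $df$ has rank two on $T$, and by equivariance on all of $\Sigma$. By Theorem~\ref{the:leg}, the harmonic map $f$ is then a conformal Legendrian immersion, and so it is minimal. As $\Sigma$ is compact, it remains to prove injectivity.

We first consider $f|_T$. The vertices have distinct images by \eqref{eq:vert}, and they are the only points of $T$ at which a coordinate of $f$ vanishes. The images of $S_1$, $S_2$, $S_3$ and $\mathring T$ are distinguished from one another by the arguments of the coordinates. On each of these four sets $f$ is injective, by Lemma~\ref{lem:side} and Proposition~\ref{pro:interior}. Hence $f|_T$ is injective.

Now suppose that two points of $\Sigma$ have the same image. After applying an element of $G$, we may write them as $p'$ and $\gamma p$ with $p,p'\in T$ and $\gamma\in G$. For each $j$, the points $f_j(p)$ and $f_j(p')=\rho_j(\gamma)f_j(p)$ of $W$ lie in one dihedral orbit, so they coincide. Thus $p'=p$, and $\rho(\gamma)$ fixes $f(p)$. We must show that $\gamma p=p$.

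We may assume $\gamma\in A$. If $p\in\mathring T$ this is automatic, because no reflection in the dihedral group fixes an interior point of $W$. If $p\in\overline{S_m}$, we replace $\gamma$ by $\gamma s_m$ when necessary. Each $\rho_j(\gamma)$ is now a rotation, so $\gamma\in A_j$ whenever $f_j(p)\neq0$. If $p=P_j$, then $\gamma\in A_j$ fixes $p$. If $p$ is not a vertex, then $\gamma\in A_1\cap A_2=\{1\}$.
\end{proof}

By (F1), a unit complex multiple of $f$ is a conformal special Legendrian embedding of the Fermat curve of degree $k$. This proves the theorem stated in the introduction.

\end{document}
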